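\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\hn}{\mathbb{H}^n}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bH}{\mathbf{H}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Removable Cantor sets in the Heisenberg group]{Removable Cantor sets and bi-Lipschitz maps in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study removable sets for Lipschitz harmonic functions in the Heisenberg groups $\hn$. In contrast with the Euclidean case, removability is not a bi-Lipschitz invariant: even a homogeneous group automorphism preserves it only if it is a similarity. For uniformly disconnected sets we measure the failure. Such a set has a removable bi-Lipschitz image if and only if it carries no measure of finite $(2n+1)$-energy. It has a non-removable bi-Lipschitz image as soon as its Hausdorff measure for the gauge $r^{2n+1}/\log\log(1/r)$ is positive, and this gauge is sharp.
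\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Riesz transform on Cantor subsets of the Heisenberg group $\hn$, and the removable singularities of Lipschitz harmonic functions, which this transform governs. We begin with the corresponding theory in $\R^d$. The following notions make sense in both settings. In $\hn$, harmonic means annihilated by the sub-Laplacian, and distances are measured in the Kor\'anyi metric.

\begin{df}
A compact set $E$ is \emph{removable} if every Lipschitz function on an open set $D\supset E$ which is harmonic in $D\setminus E$ is harmonic in $D$. A compact metric space is \emph{uniformly disconnected} if its metric is bi-Lipschitz equivalent to an ultrametric.
\end{df}

The second notion describes the Cantor sets whose gaps are never small compared with the pieces they separate, see \cite{DS}.

Painlev\'e's problem asks for a geometric description of the removable sets. In $\R^d$ it has been solved: for sets of finite $(d-1)$-dimensional measure in \cite{DM} and \cite{NTV}, and for all compact sets by Tolsa \cite{T1} in the plane and by D\k{a}browski and Tolsa \cite{DT} in higher dimensions. One of the main consequences is that bi-Lipschitz maps preserve removability, see \cite{T2} and \cite{DT}. Cantor sets were the model case. If the natural measure of a corner Cantor set gives mass $r^{d-1}\theta(r)$ to the pieces of size $r$, then, under mild assumptions on $\theta$, the set is removable exactly when
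\begin{equation}\label{eucl}
\int_0^1\theta(r)^2\,\frac{dr}{r}=\infty.
\end{equation}
This was proved in \cite{MTV} and \cite{MT}, and for the bi-Lipschitz images of these sets in \cite{GPT}.

In $\hn$ the subject was opened by Chousionis and Mattila, who showed in \cite{CM1} that certain antisymmetric Riesz-type kernels give unbounded operators on many self-similar sets. In \cite{CM2} they turned to the kernel $K$ which is relevant for removability, the horizontal gradient of the fundamental solution. They proved that the critical dimension is $2n+1$ and constructed a special family of removable self-similar sets of that dimension; see \cite{CMT} for Carnot groups. Sufficiently regular intrinsic graphs are non-removable by \cite{CFO}, \cite{FO} and \cite{CLZ}, while the operator with kernel $K$ is unbounded on some intrinsic Lipschitz graphs in $\mathbb H^1$ by \cite{CLY}. Behind all this work is the question whether the removable sets of $\hn$ have a geometric characterization like the Euclidean one.

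We show that they have no characterization which is invariant under bi-Lipschitz maps, and we find what takes its place for Cantor sets. Our main result, Theorem \ref{main}, concerns an arbitrary uniformly disconnected compact set $E\subset\hn$. All bi-Lipschitz images of $E$ are non-removable if and only if $E$ carries a measure of finite $(2n+1)$-energy. On the other hand, some image is non-removable as soon as $E$ has positive Hausdorff measure for the gauge $r^{2n+1}/\log\log(1/r)$, and this gauge cannot be improved. For Cantor sets with density $\theta$, the single threshold \eqref{eucl} thus splits into two. Some image is removable exactly when $\int_0^1\theta(r)\,dr/r=\infty$, and some image is non-removable exactly when $\theta(r)=O(1/\log\log(1/r))$.

The reason is that $K(p)+K(p^{-1})\neq0$, so that a cluster of masses exerts a net force on itself. In $\R^d$ the Riesz transform of a Cantor measure behaves like a martingale whose steps have the size of the densities $\theta_j$. In $\hn$ each step also has a drift of that size, and we can choose its direction by rearranging the cluster. If all drifts are aligned, they add up to $\sum\theta_j$. If they oppose the accumulated field, the field escapes from a fixed ball at generation $j$ with probability about $e^{-c/\theta_j}$, and this produces the iterated logarithm. The lack of antisymmetry of $K$ is pointed out in \cite{CFO}, and the idea of adding up a fixed non-zero contribution over the scales underlies the unboundedness criterion of \cite{CM2}.

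The maps in Theorem \ref{main} are defined on $E$ only. In the last section we show that linear maps of the whole group already destroy removability, however close to the identity they are. There we also determine which regular Hausdorff gauges force non-removability, and which separated self-similar sets are removable. We do not address the question from \cite{CM1} whether bounded singular integrals imply rectifiability.

\section{Notation and Setting}

Our notation is that of \cite{CM1} and \cite{CM2}, and we refer to \cite{BLU} for potential theory. Points of $\hn=\R^{2n}\times\R$ are written $p=(p',p_{2n+1})$. Let $(\cdot,\cdot)$ be the Euclidean inner product and $Jp'=(p_{n+1},\dots,p_{2n},-p_1,\dots,-p_n)$. The group law, dilations, norm and metric are
$$pq=(p'+q',\,p_{2n+1}+q_{2n+1}-2(p',Jq')),\qquad \delta_rp=(rp',r^2p_{2n+1}),$$
$$\|p\|=(|p'|^4+p_{2n+1}^2)^{1/4},\qquad d(p,q)=\|p^{-1}q\|.$$
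Here $p^{-1}=-p$. The map $p\mapsto p^*=(-p',p_{2n+1})$ is an isometric automorphism. Throughout,
$$s=2n+1,\qquad Q=2n+2.$$
Closed and open balls are denoted by $B(p,r)$ and $U(p,r)$. They are convex in $\R^{2n+1}$ and have Lebesgue measure $cr^Q$. Measures are positive, finite and compactly supported.

Let $X_i=\partial_i+2(Jp')_i\partial_{2n+1}$, $\nabla=(X_1,\dots,X_{2n})$ and $\Delta=\sum X_i^2$. We use the scale invariant Harnack inequality for harmonic functions and the maximum principle for continuous $u$ with $\Delta u\ge0$. We also use that a continuous function $u$ on $\hn$ with bounded distributional gradient is $C\|\nabla u\|_\infty$-Lipschitz. The fundamental solution is $\Gamma(p)=\gamma\|p\|^{1-s}$ with $\gamma>0$, so the potential $U^\nu(x)=\int\Gamma(y^{-1}x)\,d\nu y$ satisfies $\Delta U^\nu=-\nu$. The Riesz kernel is
$$K(p)=\nabla\Gamma(p)=\gamma(1-s)\frac{|p'|^2p'+p_{2n+1}Jp'}{\|p\|^{Q+2}}.$$
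Thus $K(p^*)=-K(p)$, while
\begin{equation}\label{even}
H(p):=K(p)+K(p^{-1})=2\gamma(1-s)\frac{p_{2n+1}Jp'}{\|p\|^{Q+2}}.
\end{equation}
If $k$ is smooth off the origin and $k(\delta_rp)=r^{-s}k(p)$, then $|k(p)|\le C\|p\|^{-s}$ and
\begin{equation}\label{cz}
|k(y_1^{-1}x_1)-k(y^{-1}x)|\le C\,\frac{d(x,x_1)+d(y,y_1)}{d(x,y)^Q}
\end{equation}
whenever $d(x,x_1)+d(y,y_1)\le d(x,y)/2$. This is \cite[Proposition 1.7]{FS} applied to $k(p)$ and $k(p^{-1})$.

\begin{df}
The truncated Riesz transforms of $\nu$ are
$$\mathcal R_r\nu(x)=\int_{d(x,y)>r}K(y^{-1}x)\,d\nu y.$$
We call $\nu$ \emph{$M$-admissible} if $\nu(B(x,r))\le Mr^s$ and $|\mathcal R_r\nu(x)|\le M$ for all $x\in\hn$ and $r>0$. We call it \emph{admissible} if this holds for some $M$.
\end{df}

The growth condition alone implies that $U^\nu$ is continuous and that the integral of $d(x,y)^{-s}$ over an annulus $r\le d(x,y)\le ar$ is at most $a^sM$. By \eqref{cz} it also gives $|\mathcal R_r\nu(x)-\mathcal R_r\nu(x_1)|\le CM$ for $d(x,x_1)\le r$. Hence, up to a constant factor, it suffices to check admissibility for $x\in\spt\nu$: compare any other point with a nearest point of the support. A weak limit of $M$-admissible measures supported in a fixed compact set is $CM$-admissible, since the truncated transforms at a given point converge for all but countably many $r$. Finally, if $\nu$ is $M$-admissible, then $\nabla U^\nu=\lim_{r\to0}\mathcal R_r\nu$ almost everywhere, so $U^\nu$ is $CM$-Lipschitz.

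\begin{lm}\label{mean}
There are $c>0$ and a smooth function $m\ge0$, supported in $B(0,1)$, with $\int m=1$ and $m(p^*)=m(p)$, such that whenever $U^\nu(x)<\infty$,
$$U^\nu(x)-\int U^\nu(x\delta_ry)m(y)\,dy\ge c\,r^{1-s}\nu(B(x,cr)).$$
\end{lm}

\begin{proof}
Let $\chi$ be smooth and concave, with $\chi(t)=t$ for $t\le\gamma$ and $\chi$ constant for large $t$. Put $G=\chi(\Gamma)$ and $m=-\Delta G=-\chi''(\Gamma)|\nabla\Gamma|^2$. The maximum principle gives $G=U^m$, and the behaviour at infinity gives $\int m=1$. Since $\Gamma(p^{-1})=\Gamma(p)$, the left side of the inequality equals
$$r^{1-s}\int(\Gamma-G)(\delta_{1/r}(x^{-1}z))\,d\nu z.$$
The function $\Gamma-G$ is non-negative, and is at least $1$ near the origin.
\end{proof}

The next tool allows us to work with positive measures. In $\R^d$ the statement follows from \cite{T1} and \cite{V}. Our proof adapts the regularity argument for the obstacle problem, compare \cite{CK}.

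\begin{pr}\label{pos}
A compact set $F\subset\hn$ with empty interior is non-removable if and only if it carries a non-zero admissible measure.
\end{pr}

\begin{proof}
If $\nu\ne0$ is admissible, then $U^\nu$ shows that $F$ is not removable.

Conversely, let $f_0$ be Lipschitz in $D\supset F$ and harmonic in $D\setminus F$, but not in $D$. Take $\varphi\in C_0^\infty(D)$ equal to $1$ near $F$, and let $q=2(\nabla\varphi,\nabla f_0)+f_0\Delta\varphi$, which is a test function. Then $f=\varphi f_0+U^q$ is $L$-Lipschitz on $\hn$ for some $L$, is harmonic off $F$ and tends to $0$ at infinity. It is not identically zero, as $\Delta f=\Delta f_0$ in $D$. After a change of sign, $f(z)>0$ at some $z\notin F$.

Let $f_\e(x)=\int\varphi_\e(y)f(y^{-1}x)\,dy$, where $\varphi_\e$ is a smooth approximate identity. These functions are smooth and $L$-Lipschitz, vanish at infinity and converge pointwise to $f$. The supports of $\sigma=-\Delta f_\e$ lie in compact sets shrinking to $F$. Minimize
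$$\int U^g g-2\int f_\e g\qquad\text{over all measurable } g \text{ with } 0\le g\le\sigma^+.$$
A minimizer $g$ exists, because $g\mapsto U^g$ is compact on $L^2$ of a bounded set. Put $\nu_\e=g\,dx$ and $u=U^g$. By the first variation, $u\le f_\e$ a.e. where $g>0$, and $u\ge f_\e$ a.e. where $g<\sigma^+$. On the open set $\{u<f_\e\}$ we therefore have $\Delta(f_\e-u)=\sigma^+-\sigma\ge0$, so this set is empty by the maximum principle. Thus $u\ge f_\e$, with equality on $\spt\nu_\e$, and
\begin{equation}\label{cone}
u(y)\ge u(x)-Ld(x,y)\qquad\text{for } x\in\spt\nu_\e,\ y\in\hn.
\end{equation}
Lemma \ref{mean} now gives $\nu_\e(B(x,r))\le CLr^s$, first for $x\in\spt\nu_\e$ and then for all $x$.

Fix $x\in\spt\nu_\e$, $r>0$ and a unit vector $e\in\R^{2n}$, and let $y=x\cdot(re/4,0)$. Write $u=u_1+u_2$, where $u_1$ is the potential of the part of $\nu_\e$ in $B(x,r)$. The growth bound gives $0\le u_1\le CLr$. It also bounds the second horizontal derivatives of $u_2$ by $CL/r$ in $B(x,r/4)$. By \eqref{cone} and Taylor's formula,
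$$-Lr/4\le u(y)-u(x)\le \tfrac r4(e,\mathcal R_r\nu_\e(x))+CLr.$$
As $e$ is arbitrary, $\nu_\e$ is $CL$-admissible. A weak limit $\nu$ along a sequence $\e\to0$ is admissible and is carried by $F$. It is non-zero, since $U^\nu(z)\ge f(z)>0$.
\end{proof}

\begin{df}
Let $(X,\varrho)$ be a compact ultrametric space of diameter at most $1$, let $0<\lambda\le1/2$ and $r_j=\lambda^j$. The closed balls of radius $r_j$ form a finite partition of $X$. We call them the \emph{cubes} of generation $j$, and for such a cube $P$ we write $r_P=r_j$. A set which occurs in several generations is counted once in each. The \emph{children} of $P$ are the cubes of generation $j+1$ contained in it.
\end{df}

Distinct cubes of generation $j$ are more than $r_j$ apart. The sum of $r_P^{-s}$ over the cubes containing both $x$ and $y$ is comparable to $\varrho(x,y)^{-s}$. So the \emph{energy} of a measure satisfies
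\begin{equation}\label{energy}
\iint\varrho(x,y)^{-s}\,d\nu x\,d\nu y\approx\sum_P\nu(P)^2r_P^{-s}.
\end{equation}
A compact metric space has \emph{zero capacity} if every non-zero measure on it has infinite energy. This property is bi-Lipschitz invariant. The cubes of a uniformly disconnected set $F\subset\hn$ are defined by means of an ultrametric with $L^{-1}\varrho\le d\le L\varrho$.

\begin{lm}\label{cubes}
Let $F\subset\hn$ be compact and uniformly disconnected.
\begin{enumerate}
\item[(a)] A measure $\nu$ on $F$ with $\nu(B(x,r))\le Cr^s$ is admissible if and only if $\int_{F\setminus P}K(y^{-1}x)\,d\nu y$ is bounded, uniformly over the cubes $P$ and the points $x\in P$. In that case the restrictions $\nu\lfloor P$ are admissible with a common constant.
\item[(b)] Each cube has at most $C\lambda^{-Q}/\log(1/\lambda)$ children, where $C=C(n,L)$.
\end{enumerate}
\end{lm}

\begin{proof}
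(a) For $x\in P$ the sets $P$ and $F\cap B(x,r_P)$ differ only inside the annulus $r_P/L\le d(x,y)\le Lr_P$. This proves the equivalence. The last claim follows by applying it to $\nu\lfloor P$ and taking differences.

(b) Let $N(r)$ be the number of $\varrho$-balls of radius $r\le r_P$ in $P$. For each such ball $R$ pick $y$ with $\dist(y,R)=r/(3L)$. On $U(y,r/(6L))$ the nearest points of $F$ lie in $R$, at a distance strictly between $r/(6L)$ and $r/(2L)$. So these balls are pairwise disjoint as $R$ and $r=3^{-i}r_P$ vary, and comparing volumes gives $\sum_{i\ge0}N(3^{-i}r_P)3^{-iQ}\le C$. Another volume count shows that $N(\lambda r_P)\lambda^Q\le CN(3^{-i}r_P)3^{-iQ}$ whenever $3^{-i}\ge\lambda$. Summing over these $i$ proves (b).
\end{proof}

\begin{df}
A \emph{gauge} is a function $h(r)=r^s\theta(r)$, $0<r\le1$, where $\theta$ is positive and non-decreasing and $\theta(r)\le C\theta(r/2)$. We write $\HH^h$ for the associated Hausdorff measure, and $h_0$ for a gauge which equals $r^s/\log\log(1/r)$ near $0$. A compact metric space is \emph{$h$-regular} if it carries a measure $\mu$ with $h(r)/C\le\mu(B(x,r))\le Ch(r)$ for all its points $x$ and all $0<r\le1$.
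\end{df}

The case $\theta=1$ is Ahlfors-David regularity. We shall use Frostman's lemma in the following form, see \cite{Ho}: a compact metric space with positive $\HH^h$ measure carries a non-zero measure $\mu$ with $\mu(B(x,r))\le h(r)$ for $0<r\le 1$.

\section{Bi-Lipschitz images and the Riesz transform}

By a \emph{bi-Lipschitz image} of $E$ we mean its image under a bi-Lipschitz map $E\to\hn$.

\begin{thm}\label{main}
Let $E\subset\hn$ be compact and uniformly disconnected.
\begin{enumerate}
\item[(i)] $E$ has a removable bi-Lipschitz image if and only if it has zero capacity.
\item[(ii)] If $\HH^{h_0}(E)>0$, then $E$ has a non-removable bi-Lipschitz image.
\item[(iii)] If $E$ is $h$-regular and $\limsup_{r\to0}h(r)/h_0(r)=\infty$, then every bi-Lipschitz image of $E$ is removable.
\end{enumerate}
\end{thm}

The proof occupies the rest of this section. One half of (i) is immediate. If $E$ carries a non-zero measure of finite energy, then so does each bi-Lipschitz image. Restrict this measure $\nu$ to the closed set where $\int d(x,y)^{-s}d\nu y\le M$. For large $M$ the restriction is non-zero and admissible, so the image is not removable.

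For the constructions we fix a homogeneous automorphism $\Psi$, that is, a continuous group automorphism commuting with the dilations. It has the form $\Psi(p)=(Sp',ap_{2n+1})$ and is bi-Lipschitz. We assume that $\Psi$ is not a similarity, which means that $\|\Psi p\|/\|p\|$ is not constant. An example is
\begin{equation}\label{psit}
\Psi_t(p)=(tp_1,\dots,tp_n,\,t^{-1}p_{n+1},\dots,t^{-1}p_{2n},\,p_{2n+1}),\qquad t>1.
\end{equation}
The removable image in (i) will be of the form $\Psi(F)$. This costs nothing and will be useful in Section 4.

Some component $H_i\circ\Psi$ is not a linear combination of $H_1,\dots,H_{2n}$. Otherwise, by \eqref{even}, the ratio $\|\Psi p\|/\|p\|$ would be independent of $p_{2n+1}\ne0$ for each $p'\neq 0$, and letting $p_{2n+1}\to\infty$ would show that it equals $|a|^{1/2}$. Fix such an $i$ and put
$$k=K_i\circ\Psi,\qquad \bK=(K,k),\qquad \bH(p)=\bK(p)+\bK(p^{-1}).$$
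Then $\bK(p^*)=-\bK(p)$, and the values of $\bH$ span $\R^{2n+1}$.

If $Z$ is a set of $N\ge2$ points, $\langle\kappa\rangle_Z$ denotes the average of a function $\kappa(p,q)$ over the ordered pairs of distinct points of $Z$. For a kernel such as $K$ we average $K(q^{-1}p)$.

\begin{lm}\label{config}
There are $c_0\in(0,1)$ and $N_0\ge2$ with the following property. For every $N\ge N_0$ and $v\in\R^{2n}$ there is a $c_0N^{-1/Q}$-separated set $Z\subset B(0,1)$ of $N$ points such that
$$\langle k\rangle_Z\ge2c_0\qquad\text{and}\qquad(v,\langle K\rangle_Z)\le-c_0|v|.$$
\end{lm}

\begin{proof}
Let $|v|=1$. By homogeneity and the symmetry $p\mapsto p^*$, every non-zero multiple of a value of $\bH$ is again a value of $\bH$. Hence $(-v,1)=\sum_{i=1}^m\bH(q_i)$ for some points $q_i$. Choose points $a_1,\dots,a_m$ far apart and let $Z_0=\{a_i,\,a_iq_i:1\le i\le m\}$. The sum of $\bK(q^{-1}p)$ over the ordered pairs of distinct points of $Z_0$ is then within $1/10$ of $(-v,1)$. Dilate $Z_0$ into $B(0,1/2)$, which multiplies this sum by some $\omega>0$. Take $\eta>0$ so small that the balls $B(z,\eta)$, $z\in Z_0$, lie in $B(0,1)$ and are at least $\eta$ apart, and that moving the points within these balls changes the sum by at most $\omega/10$.

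Write $N=\sum_{z\in Z_0}N_z$ with $|N_z-N/(2m)|\le1$. The subgroup $\delta_t\mathbb Z^{2n+1}$ is $t$-separated and invariant under $p\mapsto p^*$. For $t=c\eta N^{-1/Q}$ with $c$ small, its part in $B(0,\eta)$ contains a set $Y_z=Y_z^*$ of exactly $N_z$ points; we use pairs $\{p,p^*\}$ and, if necessary, the origin. Let $Z=\bigcup zY_z$. The pairs inside one set $zY_z$ contribute zero, because $\bK(p^*)=-\bK(p)$. Therefore, for large $N$,
$$\big|(2m)^2\omega^{-1}\langle\bK\rangle_Z-(-v,1)\big|\le1/4.$$
The same sets $Z$ serve all unit vectors within $1/4$ of $v$, and the lemma follows from the compactness of the sphere.
\end{proof}

We call the sets $Z$ of Lemma \ref{config} \emph{configurations}. Summing over dyadic annuli shows that $\langle d^{-Q}\rangle_Z\le C\log N$. Let $A$ be $8$ times a constant for which \eqref{cz} holds for $\bK$. Choose $\lambda_0\le2^{-Q-1}$ such that for all $\lambda\le\lambda_0$ we have $N_0\le(c_0/12\lambda)^Q$ and
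\begin{equation}\label{small}
4A\lambda\langle d^{-Q}\rangle_Z\le c_0\quad\text{for all configurations with }N\le(c_0/12\lambda)^Q.
\end{equation}
We say that an ultrametric space $X$ is \emph{$\lambda$-sparse} if $\lambda\le\lambda_0$ and each cube has at most $(c_0/12\lambda)^Q$ children. By Lemma \ref{cubes}(b), the set $E$ with its ultrametric is $\lambda$-sparse for small $\lambda$. From now on we fix $\lambda$ and a $\lambda$-sparse space $X$, and constants may depend on $\lambda$.

A \emph{placement} of $X$ consists of the following choices. For each cube $P$ we choose a configuration $Z$, whose cardinality is the larger of $N_0$ and the number of children of $P$. We also choose an injection $P'\mapsto p(P')$ of the children into $Z$. We then put
$$x_X=0,\qquad x_{P'}=x_P\,\delta_{r_P}(p(P')),\qquad B_P=B(x_P,2r_P).$$
The balls $B_P$ are nested, and the configurations are $12\lambda$-separated. So if two disjoint cubes $P,R$ have their smallest common ancestor in generation $i$, then
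\begin{equation}\label{sep}
8r_{i+1}\le d(x_P,x_R)\le4r_i.
\end{equation}
Consequently the centres converge to a bi-Lipschitz map of $X$ onto a compact set $F\subset\hn$. We identify $X$ with $F$, so that $P\subset B_P$. For distinct cubes $P,R$ of generation $j$, and for $x\in B_P$, $y\in B_R$, we get from \eqref{cz} and \eqref{sep} that $d(x,y)\ge d(x_P,x_R)/2$ and
\begin{equation}\label{move}
|\bK(y^{-1}x)-\bK(x_R^{-1}x_P)|\le\tfrac12Ar_j\,d(x_P,x_R)^{-Q}.
\end{equation}

The injections will be selected by averaging. If $w(P')\ge0$ are weights on the children of $P$ with sum $1$, then
\begin{equation}\label{avg}
\sum_{P'\ne P''}w(P')w(P'')\,\kappa(p(P'),p(P''))\quad\text{has mean}\quad\Big(1-\sum_{P'}w(P')^2\Big)\langle\kappa\rangle_Z
\end{equation}
over all injections into $Z$. If the weights are equal and the injection is onto, the sum equals this mean.

We first align the drifts. Let $\kappa_0(p,q)=k(q^{-1}p)-A\lambda d(p,q)^{-Q}$. By \eqref{small}, $\langle\kappa_0\rangle_Z\ge c_0$ for every configuration that can occur. The recursion in the next proof is a truncated form of the series and parallel laws for capacity on a tree, see \cite{Ly}.

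\begin{pr}\label{align}
Suppose that $X$ has zero capacity. Then there are positive weights $w(P')$, with sum $1$ over the children of each cube, such that $\Psi(F)$ is removable for every placement which satisfies, for all cubes $P$,
\begin{equation}\label{drift}
\sum_{P'\ne P''}w(P')w(P'')\,\kappa_0(p(P'),p(P''))\ge c_0\Big(1-\sum_{P'}w(P')^2\Big).
\end{equation}
If cubes of the same generation always have the same number of children, then siblings have equal weights.
\end{pr}

By \eqref{avg} such placements exist, so this proposition completes the proof of (i).

\begin{proof}
Let $b_0\ge1$ be a constant, to be chosen below in terms of $n$, $\Psi$ and $\lambda$. Given generations $J<J'$, define $b(P)=b_0r_P^{-s}$ in generation $J'$. Going backwards to generation $J$, and writing $P_i$ for the children of $P$, define
$$b^*(P)=\Big(\sum_i\frac1{b(P_i)}\Big)^{-1},\qquad b(P)=\max\{r_P^{-s}+b^*(P),\ b_0r_P^{-s}\},\qquad w(P_i)=\frac{b^*(P)}{b(P_i)}.$$
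Let $e(P)$ be the minimum, over the probability measures $\nu$ on $P$, of the sum of $\nu(R)^2r_R^{-s}$ over $P$ and its descendants $R$ up to generation $J'$. Then $e(P)=r_P^{-s}+(\sum1/e(P_i))^{-1}$, and so $b(P)\ge e(P)$ by induction. Moreover $e(P)\to\infty$ as $J'\to\infty$, since otherwise a weak limit of minimizers would have finite energy by \eqref{energy}.

We can therefore choose $0=J_0<J_1<\cdots$ with the following property. In the block $[J,J']=[J_l,J_{l+1}]$, each of the $n_l$ cubes $P$ of generation $J_l$ has $b(P)\ge l\,n_l^2$. These blocks define all the weights, and the last statement of the proposition is clear.

Suppose that \eqref{drift} holds and that $\Psi(F)$ is not removable. Apply Proposition \ref{pos} and Lemma \ref{cubes}(a) to $\Psi(F)$ and pull back by $\Psi$. We obtain a probability measure $\nu$ on $F$ and $M<\infty$ such that
\begin{equation}\label{pull}
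\nu(P)\le Mr_P^s,\qquad\Big|\int_{F\setminus P}k(y^{-1}x)\,d\nu y\Big|\le M\quad\text{for all $P$ and }x\in P.
\end{equation}
For a cube $P$ put $\nu_i=\nu(P_i)$, $\xi_i=\nu_i-w(P_i)\nu(P)$ and
$$D(P)=\sum_{i\ne i'}\int_{P_i}\int_{P_{i'}}k(y^{-1}x)\,d\nu y\,d\nu x.$$
By \eqref{move}, $r_P^sD(P)\ge\sum_{i\ne i'}\nu_i\nu_{i'}\kappa_0(p(P_i),p(P_{i'}))$. Replacing each $\nu_i$ by $w(P_i)\nu(P)$ changes this sum by at most $C\nu(P)|\xi|$, where $|\xi|^2=\sum\xi_i^2$. Also $\nu(P)^2\sum w(P_i)^2\le2\sum\nu_i^2+2|\xi|^2$. Hence \eqref{drift} gives
\begin{equation}\label{local}
r_P^sD(P)\ge\frac{c_0}2\nu(P)^2-2c_0\sum_i\nu_i^2-C_1|\xi|^2,
\end{equation}
with $C_1$ depending only on $n$, $\Psi$ and $\lambda$. We take $b_0=\max\{1,8C_1/c_0\}$.

Consider the block $[J_l,J_{l+1}]$, and let $P_0$ be a cube of generation $J_l$ with $\nu(P_0)\ge1/n_l$. Going down from $P_0$, stop at the first cubes $R$ with $b(R)=b_0r_R^{-s}$. These form a partition $\mathcal S$ of $P_0$. Let $\mathcal T$ be the family of cubes visited before stopping, and put
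$$\mathcal E=\sum_{P\in\mathcal T}\nu(P)^2r_P^{-s},\qquad\mathcal E'=\sum_{R\in\mathcal S}\nu(R)^2r_R^{-s}\le M.$$
As $\sum\xi_i=0$ and $b(P_i)w(P_i)=b^*(P)$, for $P\in\mathcal T$ we have
$$\sum_ib(P_i)\nu_i^2=b^*(P)\nu(P)^2+\sum_ib(P_i)\xi_i^2,\qquad b^*(P)=b(P)-r_P^{-s}.$$
Summing over $\mathcal T$ and using $b(P_i)\ge b_0r_P^{-s}$, we get
\begin{equation}\label{pyth}
b(P_0)\nu(P_0)^2+b_0\sum_{P\in\mathcal T}r_P^{-s}|\xi|^2\le\mathcal E+b_0\mathcal E'.
\end{equation}
Furthermore, $\sum_{P\in\mathcal T}r_P^{-s}\sum_i\nu_i^2\le\lambda^s(\mathcal E+\mathcal E')$, and $\lambda^s\le1/8$. So \eqref{local} and \eqref{pyth} yield
$$\frac{c_0}8\mathcal E-C\mathcal E'\le\sum_{P\in\mathcal T}D(P)=\sum_{R\in\mathcal S}\int_R\int_{P_0\setminus R}k(y^{-1}x)\,d\nu y\,d\nu x\le2M,$$
where the last step uses \eqref{pull}. Thus $\mathcal E\le CM$, and \eqref{pyth} gives $l\le b(P_0)\nu(P_0)^2\le CM$. This is false for large $l$.
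\end{proof}

Next we direct the drifts against the field. The exponential weight below is the usual one for random walks with a restoring drift, see \cite{Ha}. Here the bound is needed along every branch, and we obtain it by moving mass away from the branches on which the weight grows.

\begin{pr}\label{steer}
Suppose that $X$ carries a non-zero measure $\mu$ with $\mu(P)\le Cr_j^s/\log(j+2)$ for all cubes $P$ of generation $j$. Then there is a placement for which $F$ is not removable.
\end{pr}

By Frostman's lemma this proves (ii).

\begin{proof}
Let $\beta_j=3\log(j+2)$. Multiplying $\mu$ by a constant, we may assume that
$$\mu(P)\le\tau r_j^s/\beta_j$$
in generation $j$, where $\tau>0$ is as small as we wish. The constants below do not depend on $\tau$. One generation at a time, we choose the points $x_P$ and numbers $g_P>0$, and we set $\nu(P)=g_P\mu(P)$. For $P$ of generation $j$ define, with $R$ running over the other cubes of that generation,
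$$V(P)=\sum_R\nu(R)K(x_R^{-1}x_P),\qquad W(P)=Ar_j\sum_R\nu(R)d(x_P,x_R)^{-Q},$$
$$Y(P)=\phi(V(P))+W(P),\qquad\psi(P)=e^{\beta_j(Y(P)-4)},$$
where $\phi(v)=(1+|v|^2)^{1/2}$. The term $W(P)$ allows for the change in $V(P)$ caused by the later generations. We shall maintain the inequality
\begin{equation}\label{inv}
g_P+\psi(P)\le a_j:=\frac12+\sum_{0\le i<j}(i+2)^{-3}<1.
\end{equation}
For $P=X$ it holds with $g_X=1/4$, as $\psi(X)=2^{-9}$.

Assume \eqref{inv} for all cubes of generation $j$. Then $\nu\le\mu$ on these cubes, and \eqref{sep} gives $W(P)\le C\tau\sum_{i<j}r_j/r_i\le1$. Fix $P$. Let $v$ be the Euclidean gradient of $\phi$ at $V(P)$, and put
$$\kappa(p,q)=(v,K(q^{-1}p))+2A\lambda d(p,q)^{-Q}.$$
Take a configuration $Z$ for this $v$ from Lemma \ref{config}. If $|V(P)|\ge1$, then $|v|\ge1/\sqrt2$, and $\langle\kappa\rangle_Z\le0$ by \eqref{small}. Let $w(P')=\mu(P')/\mu(P)$, with arbitrary weights if $\mu(P)=0$. Choose an injection for which the sum in \eqref{avg} does not exceed its mean. For each child $P'$ put
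$$\zeta(P')=g_Pr_j^{-s}\sum_{P''\ne P'}\mu(P'')\kappa(p(P'),p(P'')),\qquad\alpha(P')=g_Pr_j^{-s}\mu(P\setminus P'),$$
and let $\bar\zeta=\sum w(P')\zeta(P')$. Then
\begin{equation}\label{sizes}
|\zeta(P')|\le C\alpha(P'),\qquad\beta_j\alpha(P')\le\tau g_P,\qquad\bar\zeta\le0\ \text{ if }|V(P)|\ge1.
\end{equation}
We define
\begin{equation}\label{g}
g_{P'}=g_P-\beta_j\psi(P)\big(\zeta(P')-\bar\zeta\,\big).
\end{equation}
The masses $\nu(P')$ add up to $\nu(P)$. By \eqref{sizes}, $|g_{P'}-g_P|\le C\tau g_P$, so $g_{P'}>0$. We make these choices in all cubes of generation $j$ and then estimate $Y(P')$.

By \eqref{move}, the cubes outside $P$ contribute to $V(P')$ a vector within $W(P)/2$ of $V(P)$. Their contribution to $W(P')$ is at most $2^Q\lambda W(P)\le W(P)/2$. The siblings of $P'$ contribute to $V(P')$ a vector of length at most $C\alpha(P')$. The gradient and the Hessian of $\phi$ have norm at most $1$. So, writing $p'=p(P')$ and $p''=p(P'')$, we have
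$$Y(P')\le Y(P)+r_j^{-s}\sum_{P''\ne P'}\nu(P'')\big[\kappa(p',p'')-A\lambda d(p',p'')^{-Q}\big]+C\alpha(P')^2.$$
Replacing $\nu(P'')$ by $g_P\mu(P'')$ costs at most $C\tau\alpha(P')$. Also $d(p',p'')\le2$ and $\alpha(P')\le\tau$. Thus for small $\tau$, with $c_1=2^{-Q-1}A\lambda$,
$$Y(P')\le Y(P)+\zeta(P')-c_1\alpha(P').$$
The number $t=\beta_j(\zeta(P')-c_1\alpha(P'))$ satisfies $|t|\le1$ and $t^2\le C\tau\beta_j\alpha(P')$. Hence $e^t\le1+t+t^2\le1+\beta_j\zeta(P')$ for small $\tau$. Together with \eqref{g} this gives
\begin{equation}\label{step}
g_{P'}+e^{\beta_j(Y(P')-4)}\le g_P+\psi(P)+\beta_j\psi(P)\bar\zeta.
\end{equation}
If $|V(P)|\ge1$, the last term is not positive. Otherwise $Y(P)\le3$, so $\psi(P)\le(j+2)^{-3}$, while $\beta_j|\bar\zeta|\le C\tau\le1$. In both cases the right side of \eqref{step} is at most $a_{j+1}<1$. In particular $Y(P')<4$, so we may replace $\beta_j$ by $\beta_{j+1}$ on the left. This proves \eqref{inv} for $P'$.

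The masses $\nu(P)$ define a non-zero measure $\nu\le\mu$ on $F$, and $\nu(B(x,r))\le Cr^s$. By \eqref{move} and \eqref{inv}, for every cube $P$ and every $x\in P$,
$$\Big|\int_{F\setminus P}K(y^{-1}x)\,d\nu y\Big|\le|V(P)|+W(P)<4.$$
So $\nu$ is admissible by Lemma \ref{cubes}(a), and $F$ is not removable.
\end{proof}

It remains to prove (iii). Now the set is given to us, and we have to show that no arrangement of it can hold back the field on all branches. We slide affine functions against the potential, in the manner of the Alexandrov-Bakelman-Pucci estimate, and use Harnack's inequality in the gaps of the set.

\begin{lm}\label{slide}
Let $F\subset\hn$ be compact and uniformly disconnected with constant $L$. Let $\nu\ne0$ be a measure on $F$ whose potential is $M$-Lipschitz. If $\nu(B(x,r))\ge tr^s$ for all $x\in\spt\nu$ and all $r\in[\rho,R]$, then
$$t\,(\log(R/\rho)-C)\le CM,\qquad C=C(n,L).$$
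\end{lm}

\begin{proof}
Let $u=U^\nu$, $\Lambda=3L^2+1$ and $R_j=(\Lambda+1)^{-j}R$, and let $c$ be the constant of Lemma \ref{mean}, which we may take less than $1$. We claim that there is $c_2=c_2(n,L)>0$ with the following property. For $j=0$, and for all $j$ with $cR_j\ge\rho$, there is a point $x^j\in\spt\nu$ such that
\begin{equation}\label{touch}
w_j(y):=u(x^j)-u(y)+jc_2t\,(y_1-x^j_1)\ge0\qquad\text{for }y\in B(x^j,R_j).
\end{equation}
Taking $y=x^j\cdot(-R_je_1,0)$ in \eqref{touch} gives $jc_2t\le M$, so the claim implies the lemma.

For $j=0$ let $x^0$ be a point of $\spt\nu$ where $u$ attains its global maximum. Suppose that $x^j$ has been found, and put $\delta=R_{j+1}$. Let $\mathcal C$ be the component of $\{y:\dist(y,F)\le\delta\}$ which contains $x^j$. Any two points of $F\cap\mathcal C$ are joined by a chain in $F$ with steps at most $3\delta$. By the ultrametric inequality they are at most $3L^2\delta$ apart. Hence
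$$B(x^j,\delta)\subset\mathcal C\subset B(x^j,\Lambda\delta).$$
Let $\Omega$ be the unbounded component of $\hn\setminus\mathcal C$, let $D=\hn\setminus\Omega$ and $\Sigma=\partial D$. Then $\mathcal C\subset D\subset B(x^j,\Lambda\delta)$, and $\dist(y,F)=\delta$ for $y\in\Sigma$. Moreover $\Sigma$ is connected. Indeed, by Brouwer's theorem each complementary component of a continuum in $\R^m$, $m\ge2$, has connected boundary; see \cite[Chapter II]{W}.

We have $\Delta w_j=\nu\ge0$. As $\int y_1m(y)\,dy=0$, Lemma \ref{mean} shows that the average $\int w_j(x^j\delta_ry)m(y)\,dy$ with $r=\delta$ is at least $c^{s+1}t\delta$. By the maximum principle, $\max_\Sigma w_j\ge c^{s+1}t\delta$. In each ball $U(y,\delta)$ with $y\in\Sigma$ the function $w_j$ is harmonic and non-negative. Since $\Sigma$ is connected and lies in $B(x^j,\Lambda\delta)$, a bounded number of applications of Harnack's inequality gives
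$$\min_\Sigma w_j\ge c_3t\delta,\qquad c_3=c_3(n,L)>0.$$

Put $c_2=c_3/(2\Lambda)$. The function $w_j(y)+c_2t(y_1-x^j_1)$ is positive on $\Sigma$, vanishes at $x^j$ and is harmonic off $\spt\nu$. So it attains its minimum over $D$ at some point $x^{j+1}\in\spt\nu$. This point is at distance at least $\delta$ from $\Sigma$, whence $B(x^{j+1},\delta)\subset D$. This is \eqref{touch} for $j+1$.
\end{proof}

We can now finish the proof of Theorem \ref{main}. The assumptions of (iii) are bi-Lipschitz invariant, so it suffices to show that $E$ itself is removable. If it is not, it carries an admissible probability measure $\nu$. Let $\mu$ be an $h$-regular probability measure on $E$. We now use the cubes with $\lambda=1/2$, and we put $\theta_j=\theta(2^{-j})$. Then $\mu(P)\approx2^{-js}\theta_j$ in generation $j$, and
\begin{equation}\label{limsup}
\limsup_{j\to\infty}\theta_j\log j=\infty.
\end{equation}
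Let $g_j$ be the function equal to $g_P=\nu(P)/\mu(P)$ on each cube $P$ of generation $j$. This is a martingale with respect to $\mu$, and
\begin{equation}\label{l2}
\|g_j\|^2_{L^2(\mu)}=\int g_j\,d\nu\le C/\theta_j.
\end{equation}

Fix a large $J$, and let $m=\lceil C_2/\theta_J\rceil$ with a large constant $C_2$ independent of $J$. Let $P$ be a cube of generation $j\le J-m$ with $g_P\ge1/2$. We claim that some cube $R\subset P$ of generation $j+m$ has $g_R<g_P/2$. Otherwise $\nu\ge\mu/4$ on all descendants of $P$ up to that generation. Therefore
$$\nu(P\cap B(x,r))\ge c\,\theta_Jr^s\qquad\text{for }x\in P,\quad L2^{-j-m}\le r\le2^{-j}.$$
By Lemma \ref{cubes}(a) the potentials of the measures $\nu\lfloor P$ are uniformly Lipschitz. So Lemma \ref{slide} gives $\theta_J(m-C)\le C$, which is false if $C_2$ is large enough.

Since $h$ is doubling, this cube satisfies $\mu(R)\ge e^{-Cm}\mu(P)$. Also $\nu(\{g_j\ge1/2\})\ge1/2$. Hence
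$$\|g_{j+m}-g_j\|^2_{L^2(\mu)}\ge\frac{e^{-Cm}}4\sum_{g_P\ge1/2}g_P^2\mu(P)\ge\frac{e^{-Cm}}{16}.$$
Adding these inequalities for $j=0,m,2m,\dots$ and using orthogonality and \eqref{l2}, we obtain
$$\lfloor J/m\rfloor e^{-Cm}\le C/\theta_J\le Cm.$$
By \eqref{limsup} there is a sequence $J\to\infty$ along which $m=o(\log J)$, and along it this inequality fails. Thus $E$ is removable, and Theorem \ref{main} is proved. \qed

\section{Cantor sets, automorphisms and self-similar sets in $\hn$}

We now apply Theorem \ref{main} to regular Cantor sets, for which it gives a complete answer. Throughout, $h(r)=r^s\theta(r)$ is a gauge.

\begin{thm}\label{tri}
Let $E\subset\hn$ be compact, uniformly disconnected and $h$-regular. Then $E$ has a removable bi-Lipschitz image if and only if
\begin{equation}\label{A}
\int_0^1\theta(r)\,\frac{dr}r=\infty,
\end{equation}
and it has a non-removable bi-Lipschitz image if and only if
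\begin{equation}\label{B}
\limsup_{r\to0}\,\theta(r)\log\log(1/r)<\infty.
\end{equation}
\end{thm}

\begin{proof}
The number of cubes of generation $j$ is comparable to $1/h(r_j)$. By \eqref{energy} and the Cauchy-Schwarz inequality, every probability measure on $E$ has energy at least $c\sum_j\theta(r_j)$. The regular measure has energy at most $C\sum_j\theta(r_j)$. So \eqref{A} is equivalent to zero capacity, and the first statement is Theorem \ref{main}(i). If \eqref{B} holds, the regular measure shows that $\HH^{h_0}(E)>0$. Hence the second statement follows from parts (ii) and (iii).
\end{proof}

For instance, let $\theta(r)=(\log(1/r))^{-a}$ near $0$. For every $0<a\le1$ some images of $E$ are removable and others are not. The Euclidean criterion \eqref{eucl} gives removability exactly for $a\le1/2$.

We call $\theta$ \emph{slowly varying} if $\theta(r/2)/\theta(r)\to1$ as $r\to0$. For such $\theta$ the sets of Theorem \ref{tri} exist, by the following construction.

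\begin{df}\label{model}
Let $\theta$ be slowly varying. Take $\lambda\le\lambda_0$ so small that
$$N_0\le\lambda^{-s}/2\qquad\text{and}\qquad4\lambda^{-s}\le(c_0/12\lambda)^Q.$$
By making $\theta$ constant on an interval $[r_0,1]$, which changes it by a bounded factor, we may assume that $\theta(\lambda r)\ge\theta(r)/2$ for all $r$. Let $M_j$ be the power of $2$ with $M_j\le h(1)/h(\lambda^j)<2M_j$. We define
$$X_\theta=\prod_{j\ge0}\{1,\dots,M_{j+1}/M_j\},$$
with $\varrho(x,y)=\lambda^j$ if $x$ and $y$ first differ in the $j$-th coordinate.
\end{df}

The integers $M_{j+1}/M_j$ lie between $\lambda^{-s}/2$ and $4\lambda^{-s}$. So $X_\theta$ is $\lambda$-sparse, and its uniform measure is $h$-regular. Any placement of it is a uniformly disconnected $h$-regular subset of $\hn$. By Theorem \ref{main}(iii), the gauge $h_0$ in Theorem \ref{main}(ii) therefore cannot be replaced by any gauge $h$ with slowly varying $\theta$ and $\limsup_{r\to0}h(r)/h_0(r)=\infty$.

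\begin{thm}\label{aut}
Let $\Psi$ be a homogeneous automorphism of $\hn$ which is not a similarity. Let $\theta$ be slowly varying and satisfy \eqref{A} and \eqref{B}. Then there is a compact, uniformly disconnected, $h$-regular set $F\subset\hn$ such that $F$ is not removable and $\Psi(F)$ is removable.
\end{thm}

\begin{proof}
Use this $\Psi$ in Section 3. By \eqref{B}, Proposition \ref{steer} applies to $X_\theta$ with its uniform measure. It gives a placement for which $F$ is not removable. By \eqref{A}, the space $X_\theta$ has zero capacity, and Proposition \ref{align} assigns equal weights to siblings. Every cube has at least $N_0$ children, so all injections of our placement are onto. By the remark after \eqref{avg}, and since $\langle\kappa_0\rangle_Z\ge c_0$ for every configuration used, the placement satisfies \eqref{drift}. Hence $\Psi(F)$ is removable.
\end{proof}

A homogeneous automorphism which is a similarity multiplies $\Delta$ by a constant, and so it preserves removability. Theorem \ref{aut} shows that no other homogeneous automorphism does. The map $\Psi_t$ of \eqref{psit} is linear and $t$-bi-Lipschitz, with $t>1$ arbitrary. Thus no condition which is invariant under bi-Lipschitz homeomorphisms of $\hn$, or even under these linear maps, can characterize the removable sets. The theorem also says that $\Delta$ and its pull-back by $\Psi$, which is another sub-Laplacian on the same group, have different removable sets.

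It was shown in \cite{CM2} that compact sets with $\HH^{2n+1}$ measure zero are removable, and that those of dimension greater than $2n+1$ are not. We can now locate the exact boundary for the second statement.

\begin{cor}
Let $\theta$ be slowly varying. All compact sets $E\subset\hn$ with $\HH^h(E)>0$ are non-removable if and only if $\int_0^1\theta(r)\,dr/r<\infty$.
\end{cor}

\begin{proof}
If the integral converges, a Frostman measure on $E$ has $\int d(x,y)^{-s}d\mu y$ bounded. It is therefore admissible, and its potential shows that $E$ is not removable. If the integral diverges, Theorem \ref{tri} and Definition \ref{model} provide a removable $h$-regular set, and this set has positive $\HH^h$ measure.
\end{proof}

Finally, consider a self-similar set $E=\bigcup_{i=1}^NS_i(E)$, where the $S_i$ are contracting similarities of $\hn$ and the pieces $S_i(E)$ are pairwise disjoint. The Cantor sets constructed in \cite[Section 4]{CM1} are of this kind. Such a set is uniformly disconnected and Ahlfors-David regular. Theorem \ref{main}(iii) with $\theta=1$ settles the critical dimension, and the results of \cite{CM2} just quoted settle the other dimensions.

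\begin{cor}
A self-similar subset of $\hn$ with pairwise disjoint pieces is removable if and only if its Hausdorff dimension is at most $2n+1$.
\end{cor}

\begin{thebibliography}{MTV}

\bibitem[BLU]{BLU} A. Bonfiglioli, E. Lanconelli and F. Uguzzoni, \emph{Stratified Lie Groups and Potential Theory for their Sub-Laplacians}, Springer, 2007.

\bibitem[CK]{CK} L. A. Caffarelli and D. Kinderlehrer, Potential methods in variational inequalities, J. Analyse Math. 37 (1980), 285--295.

\bibitem[CFO]{CFO} V. Chousionis, K. F\"assler and T. Orponen, Boundedness of singular integrals on $C^{1,\alpha}$ intrinsic graphs in the Heisenberg group, Adv. Math. 354 (2019), 106745.

\bibitem[CLY]{CLY} V. Chousionis, S. Li and R. Young, The Riesz transform on intrinsic Lipschitz graphs in the Heisenberg group, arXiv:2207.03013.

\bibitem[CLZ]{CLZ} V. Chousionis, S. Li and L. Zhang, Singular integrals on $C^{1,\alpha}$ intrinsic graphs in step 2 Carnot groups, arXiv:2503.09779.

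\bibitem[CMT]{CMT} V. Chousionis, V. Magnani and J. T. Tyson, Removable sets for Lipschitz harmonic functions on Carnot groups, Calc. Var. Partial Differential Equations 53 (2015), 755--780.

\bibitem[CM1]{CM1} V. Chousionis and P. Mattila, Singular integrals on Ahlfors-David regular subsets of the Heisenberg group, J. Geom. Anal. 21 (2011), 56--77.

\bibitem[CM2]{CM2} V. Chousionis and P. Mattila, Singular integrals on self-similar sets and removability for Lipschitz harmonic functions in Heisenberg groups, J. Reine Angew. Math. 691 (2014), 29--60.

\bibitem[DT]{DT} D. D\k{a}browski and X. Tolsa, The measures with $L^2$-bounded Riesz transform and the Painlev\'e problem, arXiv:2402.08615.

\bibitem[DM]{DM} G. David and P. Mattila, Removable sets for Lipschitz harmonic functions in the plane, Rev. Mat. Iberoamericana 16 (2000), 137--215.

\bibitem[DS]{DS} G. David and S. Semmes, \emph{Fractured Fractals and Broken Dreams}, Oxford University Press, 1997.

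\bibitem[FO]{FO} K. F\"assler and T. Orponen, Riesz transform and vertical oscillation in the Heisenberg group, arXiv:1810.13122.

\bibitem[FS]{FS} G. B. Folland and E. M. Stein, \emph{Hardy Spaces on Homogeneous Groups}, Princeton University Press, 1982.

\bibitem[GPT]{GPT} J. Garnett, L. Prat and X. Tolsa, Lipschitz harmonic capacity and bilipschitz images of Cantor sets, Math. Res. Lett. 13 (2006), 865--884.

\bibitem[Ha]{Ha} B. Hajek, Hitting-time and occupation-time bounds implied by drift analysis with applications, Adv. in Appl. Probab. 14 (1982), 502--525.

\bibitem[Ho]{Ho} J. D. Howroyd, On dimension and on the existence of sets of finite positive Hausdorff measure, Proc. London Math. Soc. 70 (1995), 581--604.

\bibitem[Ly]{Ly} R. Lyons, Random walks, capacity and percolation on trees, Ann. Probab. 20 (1992), 2043--2088.

\bibitem[MT]{MT} J. Mateu and X.~Tolsa, Riesz transforms and harmonic Lip$_1$-capacity in Cantor sets, Proc. London Math. Soc. 89 (2004), 676--696.

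\bibitem[MTV]{MTV} J. Mateu, X. Tolsa and J. Verdera, The planar Cantor sets of zero analytic capacity and the local $T(b)$-theorem, J. Amer. Math. Soc. 16 (2003), 19--28.

\bibitem[NTV]{NTV} F. Nazarov, X. Tolsa and A. Volberg, The Riesz transform, rectifiability, and removability for Lipschitz harmonic functions, Publ. Mat. 58 (2014), 517--532.

\bibitem[T1]{T1} X. Tolsa, Painlev\'e's problem and the semiadditivity of analytic capacity, Acta Math. 190 (2003), 105--149.

\bibitem[T2]{T2} X. Tolsa, Bilipschitz maps, analytic capacity, and the Cauchy integral, Ann. of Math. 162 (2005), 1243--1304.

\bibitem[V]{V} A. Volberg, \emph{Calder\'on-Zygmund Capacities and Operators on Nonhomogeneous Spaces}, CBMS Regional Conference Series in Mathematics 100, Amer. Math. Soc., 2003.

\bibitem[W]{W} R. L. Wilder, \emph{Topology of Manifolds}, Amer. Math. Soc. Colloquium Publications 32, 1949.

\end{thebibliography}

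\end{document}
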